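\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\C}{\mathcal C}

\title{Small classes of structures,\\indiscernibles, and the number of unlabelled graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A class of finite graphs is small if it has at most $n!\,c^n$ labelled members
with $n$ vertices. We prove that every hereditary small class has only
exponentially many unlabelled members. This follows from an inequality between
labelled and unlabelled counts that holds for all hereditary classes of
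relational structures. We also prove that smallness of a hereditary class is
preserved by first-order transductions.
\end{abstract}

\section{Introduction}

There are two common ways of saying that a class contains few graphs. It is
\emph{small} if it has at most $n!\,c^n$ members on the vertex set
$\{1,\ldots,n\}$, and \emph{tiny} if it has at most $c^n$ members with $n$
vertices up to isomorphism, in each case for some constant~$c$. Every tiny class
is small. For the main examples the two properties were established separately,
using the structure of the graphs in question. Norine, Seymour, Thomas and
Wollan~\cite{nstw} proved that proper minor-closed classes are small, and Amini,
Fomin and Saurabh~\cite{afs} that they are tiny. Classes of bounded twin-width
were shown to be small in~\cite{tww2} and tiny in~\cite{twwperm}. They do not
exhaust the hereditary small classes~\cite{tww7}. This leaves the question
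whether every hereditary small class is tiny (see \cite{twwperm,unwieldy}),
which to our knowledge has remained open.

We answer it affirmatively, for relational structures of any arity. In fact, if
an arbitrary hereditary class has $\ell_n$ labelled and $u_n$ unlabelled members
of size~$n$, then
\[
\frac{\ell_n}{n!}\;\le\; u_n\;\le\; 2L^n\max_{m\le n}\frac{\ell_m}{m!},
\]
where $L$ depends only on the arity.

Our results have a parallel in those of Adler and Adler~\cite{aa}. They recognised
nowhere density as a notion from stability theory, and showed that several
dividing lines coincide on subgraph-closed classes. The reason for the collapse
is that a class closed under deletion contains, together with one dense
configuration, all the patterns that can be cut out of it. They also pointed out
that combinatorial tameness notions tend to depend on the choice of signature,
and asked whether tools such as indiscernibles have a use for classes of finite
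graphs. In the case of smallness, indiscernible sets turn out to
account for the gap between labelled and unlabelled counting, up to an
exponential factor. A counting argument then shows that
a hereditary small class has only linearly many types. It follows that smallness
survives the addition of colours and of definable relations, so that it is
preserved by first-order transductions.

Some logical consequences of smallness were known before. Hereditary tiny
classes of structures are monadically dependent by work of Braunfeld and
Laskowski~\cite{bl}, and so are hereditary small classes of graphs by work of
Dreier, M\"ahlmann and Toru\'nczyk~\cite{dmt}. This says that no transduction
produces \emph{all} graphs. Preservation of smallness itself was known under the
assumption of bounded twin-width~\cite{tww1,tww2}. Closest to the second half of
this paper is the recent theorem of Sylvester, Zamaraev and
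Zhukovskii~\cite{szz} that hereditary small classes of graphs have linear
neighbourhood complexity, which improves a bound of $O(n\log n)$
from~\cite{bdsz}. Our bound on types extends it to all arities. We need this
extension even for transductions of graphs, because subformulas can have more
than two free variables.

\section{Labelled and unlabelled structures}

All structures are finite and non-empty. Each class has a fixed finite
relational signature, and $r\ge2$ denotes an upper bound on the arities. We do
not distinguish between a structure $M$ and its universe, and we write $M[W]$
for the substructure induced on~$W$. Classes are closed under isomorphism. A
class is \emph{hereditary} if it is also closed under induced substructures.
Logarithms are to base~2.

For a class $\C$, let $\ell_n$ be the number of its members with universe
$\{1,\ldots,n\}$, and let $u_n$ be the number of their isomorphism types. As for
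graphs, $\C$ is \emph{small} if there is $c\ge 1$ such that $\ell_n\le n!\,c^n$
for all~$n$, and \emph{tiny} if there is $c\ge1$ such that $u_n\le c^n$ for
all~$n$. The orbit-stabiliser theorem gives the following.

\begin{remark}\label{rem:orbit}
We have $\ell_n/n!=\sum_M 1/|\Aut(M)|$, where $M$ runs through the isomorphism
types of size $n$ in~$\C$. In particular $\ell_n/n!\le u_n$, and for every $L$
at most $L^n\ell_n/n!$ of these isomorphism types satisfy $|\Aut(M)|\le L^n$.
\end{remark}

So we have to understand structures with more than exponentially many
automorphisms.

\section{Large permutation groups}

In this section we show that a permutation group of large order contains many
alternating groups that act in a very simple way on small, disjoint sets. That
large order forces large alternating composition factors is well
known~\cite{bcp}, and Kempe, Pyber and Shalev~\cite{kps} showed that it forces
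elements of small support. We need more precise information, which we derive
from the following bound.\footnote{Its proof does not use the classification of
finite simple groups.}

\begin{fact}[Praeger, Saxl \cite{ps}]\label{fact:ps}
A primitive permutation group of degree $d$ that does not contain $\Alt(d)$ has
order at most~$4^d$.
\end{fact}

A subgroup $A$ of a finite group $\Gamma$ is \emph{subnormal} if there is a
chain $A=A_0\trianglelefteq A_1\trianglelefteq\cdots\trianglelefteq A_j=\Gamma$.
We call it an \emph{atom} if moreover it has exactly one maximal normal
subgroup, and the quotient by this subgroup is non-abelian. This simple quotient
is the \emph{head} of~$A$. Every non-trivial quotient of an atom maps onto its
head. In particular atoms are perfect. An atom of $\Gamma$ is an atom of every
subgroup that contains it, and an atom of a subnormal subgroup of $\Gamma$ is an
atom of~$\Gamma$. The next lemma is due to Wielandt~\cite{wielandt}. We include
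the short proof.

\begin{lemma}\label{lem:wielandt}
Let $\phi$ be a homomorphism from a finite group $H$ onto a non-abelian simple
group~$T$. Then exactly one atom of $H$ has non-trivial image, and its head is
isomorphic to~$T$.
\end{lemma}
\begin{proof}
The image of a subnormal subgroup is $1$ or $T$. In the second case we call the
subgroup \emph{full}. We show by induction on $|H|$ that the intersection of two
full subnormal subgroups $A,B$ is full. This is clear if one of them is~$H$.
Otherwise $A\le X$ and $B\le Y$ for proper normal subgroups $X,Y$ of~$H$. As $T$
is perfect, $X\cap Y\ge[X,Y]$ is full. The induction hypothesis for $X$ shows
that $A\cap Y$ is full, and then the induction hypothesis for $Y$ shows that
$A\cap B$ is full.

Hence there is a least full subnormal subgroup~$A$. Its proper normal subgroups
lie in $\ker\phi$, so it is an atom with head~$T$. If $B$ is any full atom, then
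$B\cap\ker\phi$ is its maximal normal subgroup and therefore contains all its
proper subnormal subgroups. Thus $B=A$.
\end{proof}

By applying this to each step of a composition series, and noting that an atom
has trivial image in every abelian group, we obtain:

\begin{remark}\label{rem:factors}
Let $N\le H$ be normal subgroups of $\Gamma$. The heads of the atoms of $\Gamma$
that are contained in $H$ but not in $N$ are precisely the non-abelian
composition factors of $H/N$, with multiplicities.
\end{remark}

The \emph{support} of a permutation or of a permutation group is the set of
points that it moves. The following variant of Bochert's classical commutator
argument is checked by evaluating both sides. We compose from right to left.

\begin{remark}\label{rem:commutator}
Let $X$ be the intersection of the supports of two permutations $\alpha,\beta$,
and suppose that $\alpha X$ and $\beta X$ are disjoint from~$X$. Then
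$\alpha\beta\alpha^{-1}\beta^{-1}$ is the product of the disjoint 3-cycles
$(x\;\,\alpha x\;\,\beta x)$, $x\in X$.
\end{remark}

By a \emph{matrix} in a set $V$ we mean a non-empty matrix whose entries are
pairwise distinct elements of~$V$. A permutation of its rows is regarded as a
permutation of $V$ that preserves each column and fixes all points outside the
matrix. We call it \emph{even} if it is even as a permutation of the rows.

\begin{lemma}\label{lem:group}
Let $k\ge64$ be a power of two and $L=2^{34}k^4$. Let $\Gamma$ be a permutation
group on a set $V$ of $n$ points, with $|\Gamma|>L^n$. Then for some power of
two $s\ge k$ there are at least $n/s^2$ pairwise disjoint matrices in $V$, each
with $s$ rows and at most $2\sqrt s$ columns, all of whose even row permutations
belong to~$\Gamma$.
\end{lemma}
\begin{proof}
We first discard the composition factors that contribute only exponentially to
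$|\Gamma|$. Among the atoms that remain we then find many with small disjoint
supports, and from each of these we extract a matrix.

For every orbit $\Omega$ fix a maximal chain $\mathcal B_0,\ldots,\mathcal B_h$
of $\Gamma$-invariant partitions, leading from $\{\Omega\}$ to the partition
into singletons. Let $\Gamma_i$ be the kernel of the action of $\Gamma$ on
$\mathcal B_i$. At \emph{level} $i$ of $\Omega$, where $1\le i\le h$, we refer
to the members of $\mathcal B_{i-1}$ as \emph{blocks} and to the members of
$\mathcal B_i$ as \emph{cells}. Say there are $b_i$ blocks, each consisting of
$d_i$ cells of size $a_i$, so that $|\Omega|=a_ib_id_i$. The stabiliser of a
block induces a primitive group $P_i$ on its cells, and $\Gamma_{i-1}/\Gamma_i$
embeds in $P_i^{b_i}$. We call the level \emph{regular} if
\[
P_i\ge\Alt(d_i),\qquad d_i\ge4k\qquad\text{and}\qquad d_i\ge2a_i.
\]

Put $e_i=b_i$ if the level is regular, and $e_i=\log|\Gamma_{i-1}/\Gamma_i|$
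otherwise. At an irregular level $|P_i|\le(4ka_i)^{d_i}$, either by
Fact~\ref{fact:ps} or because $d_i\le4ka_i$. So in both cases
$e_i\le|\Omega|\log(4ka_i)/a_i$. We have $a_{i-1}\ge2a_i$ and
$\log a\le2\sqrt a$, hence $\sum_i1/a_i\le2$ and $\sum_i(\log a_i)/a_i\le7$.
The sum of the numbers $e_i$ over all levels of all orbits is therefore at most
$\gamma n$, where $\gamma=2\log k+11$.

Let the \emph{weight} of a composition factor be the logarithm of its order, and
let the weight of an atom be that of its head. The abelian composition factors
of $\Gamma_{i-1}/\Gamma_i$ have total weight at most~$e_i$. To see this at a
regular level, pass from $\Gamma_{i-1}$ to $\Gamma_i$ by taking the kernel on
the cells of one block at a time. Each of the $b_i$ quotients is isomorphic to a
subnormal subgroup of $P_i$, i.e.\ to $1$, $\Alt(d_i)$ or $\Sym(d_i)$.
Similarly, taking the kernel on one orbit at a time gives a series for $\Gamma$
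with one quotient for each orbit, isomorphic to a normal subgroup of the group
induced on that orbit. So the abelian composition factors of $\Gamma$ have total
weight at most~$\gamma n$.

An atom $A$ that acts non-trivially on $\Omega$ \emph{belongs} to the unique
level $i$ of $\Omega$ with $A\le\Gamma_{i-1}$ and $A\not\le\Gamma_i$. We call
$A$ \emph{good} if all levels to which it belongs, in all orbits, are regular.
By Remark~\ref{rem:factors} the other atoms have total weight at most
$\gamma n$. Since $\log L=2\gamma+12$, the same remark shows that the good atoms
have total weight greater than~$12n$.

Suppose $A$ belongs to the regular level $i$ of $\Omega$, and let $D$ be a block
of this level. As $A$ is perfect and subnormal in the stabiliser of $D$, it
induces either the trivial group or $\Alt(d_i)$ on the cells of~$D$. The second
case occurs for at least one block, so the head of $A$ is $\Alt(d_i)$. We call
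$d_i$ the \emph{degree} of~$A$. In the first case $A$ fixes $D$ pointwise,
because a non-trivial quotient of $A$ has order at least $d_i!/2>a_i!$. Thus the
support of a good atom of degree $d$ is a disjoint union of blocks, on the cells
of each of which it induces $\Alt(d)$.

Next we claim that distinct good atoms with degrees in an interval $[S,2S)$ have
disjoint supports. Suppose two such atoms move the same point of~$\Omega$. If
they belonged to levels $i<j$ of $\Omega$, we would have $d_i\ge2a_i\ge2d_j$,
which is impossible. So they belong to the same level, and both induce the
alternating group on the cells of the same block~$D$. They are then equal by
Lemma~\ref{lem:wielandt}, applied to the group of elements that stabilise $D$
and permute its cells evenly.

There is a power of two $S\ge4k$ such that at least $2n/S^{3/2}$ good atoms have
degree in $[S,2S)$. For otherwise the total weight of the good atoms would be at
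most
\[
\sum_{S}\frac{2n}{S^{3/2}}\cdot2S\log(2S)\;\le\;4n\sum_{j\ge8}\frac{j+1}{2^{j/2}}\;<\;12n.
\]
Put $s=S/4$. As their supports are disjoint, at least $n/S^{3/2}\ge n/s^2$ of
these atoms have a support of size at most $S^{3/2}$. It remains to find a
suitable matrix in the support of each such atom~$A$.

Let $d$ be the degree of~$A$. Each block in its support yields an isomorphism
from the head of $A$ to $\Alt(d)$. Since $d>6$, all automorphisms of $\Alt(d)$
are induced by $\Sym(d)$, so we can number the cells of each block in such a way
that these isomorphisms coincide. Let $Z_j$ be the union of the cells with
number~$j$. The sets $Z_1,\ldots,Z_d$ partition the support, they have a common
size $p\le\sqrt S=2\sqrt s$, and $A$ induces $\Alt(d)$ on them.

By Bertrand's postulate there is a prime $q$ with $d/4<q\le d/2$. Note that
$q>s\ge p$. Every $q$-cycle on the sets $Z_j$ is induced by an element of $A$
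that fixes the other $d-q$ sets pointwise: take any element that induces it, and
raise it to a power that is divisible by $p!$ and congruent to 1 modulo~$q$. Let
$\sigma$ and $\tau$ be such elements for the cycles $(1,2,\ldots,q)$ and
$(1,q+1,\ldots,2q-1)$. Enumerate $Z_1$ as a tuple $\bar z$ and consider the
matrix with the $q+1$ rows
\[
\bar z,\quad\tau\bar z,\quad\sigma\bar z,\quad\sigma^2\bar z,\quad\ldots,\quad\sigma^{q-1}\bar z.
\]
By Remark~\ref{rem:commutator}, for $0<i<q$ the commutator of $\sigma^i$ and
$\tau$ is a 3-cycle on the rows $\bar z,\sigma^i\bar z,\tau\bar z$. These
3-cycles generate all even row permutations. Any $s$ of the rows form a matrix
as required.
\end{proof}

\section{Indiscernible arrays}

An \emph{array} of a structure $M$ is a matrix in $M$ all of whose row
permutations are automorphisms. In model theoretic terms, its rows form an
indiscernible set of tuples over the rest of the structure. We will shorten
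arrays and show that very little information is lost. The idea of shrinking and
stretching a structure along indiscernible sets comes from Lachlan's theory of
stable homogeneous structures~\cite{lachlan}. Here there is no homogeneity, and
no bound on the number or width of the arrays.

\begin{remark}\label{rem:even}
A matrix with at least $r+2$ rows is an array as soon as its even row
permutations are automorphisms.
\end{remark}

Indeed, a tuple of length at most $r$ misses two rows, so on this tuple every
row permutation agrees with an even one.

An array is \emph{irreducible} if no proper non-empty subset of its columns
forms an array. Every array can be made irreducible by dropping columns. We call
an array \emph{$p$-tall} if it is irreducible and has at most $p$ columns and at
least $3p+r+2$ rows.

\begin{lemma}\label{lem:shrink}
Let $H$ be obtained from $M$ by deleting rows from some pairwise disjoint
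irreducible arrays, leaving at least $r+2$ rows of each. Then what remains of
each array is an irreducible array of~$H$.
\end{lemma}
\begin{proof}
Let $F$ be one of the arrays. Its remainder is clearly an array of~$H$. Suppose
that a non-empty set $J$ of columns of the remainder forms an array of~$H$. Fix
two remaining rows, and let $\pi$ be the permutation of $M$ that exchanges their
entries in the columns of~$J$. For every tuple $\bar a\in M$ of length at most
$r$ there is a product $\gamma$ of row permutations of the given arrays that
maps $\bar a$ into $H$ and fixes the two rows. The supports of $\gamma$ and
$\pi$ are disjoint, so for every relation $R$ of the appropriate arity
\[
R(\bar a)\iff R(\gamma\bar a)\iff R(\pi\gamma\bar a)\iff R(\gamma\pi\bar a)\iff R(\pi\bar a).
\]
Hence $\pi\in\Aut(M)$. Conjugating $\pi$ by the row permutations of $F$, we see
that the columns $J$ of $F$ form an array of~$M$. So $J$ contains all columns.
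\end{proof}

\begin{lemma}\label{lem:rows}
Let $F$ and $F'$ be $p$-tall arrays of~$H$. If a row $Z$ of $F$ meets a row $Z'$
of $F'$, then $Z$ and $Z'$ are equal as sets.
\end{lemma}
\begin{proof}
Let $X=Z\cap Z'$. Choose two rows $Z_1,Z_2$ of $F$ that are disjoint from $Z'$,
and then a row $Z_1'$ of $F'$ that is disjoint from $Z\cup Z_1\cup Z_2$. Let
$\alpha_j$ be the automorphism that exchanges the rows $Z$ and $Z_j$, and let
$\beta$ be the one that exchanges $Z'$ and~$Z_1'$. The supports of $\alpha_j$
and $\beta$ intersect in~$X$. By Remark~\ref{rem:commutator}, the two
commutators are 3-cycles on the rows of the matrix with rows
$X,\alpha_1X,\alpha_2X,\beta X$, and they generate all its even row
permutations. In particular a 3-cycle on $X,\alpha_1X,\alpha_2X$ is an
automorphism. By conjugating it with the row permutations of $F$ and using
Remark~\ref{rem:even}, we see that the columns of $F$ that meet $X$ form an
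array. As $F$ is irreducible, $X=Z$. By symmetry $X=Z'$.
\end{proof}

It follows that a single entry of a tall array tells us how to add a row to it.

\begin{lemma}\label{lem:stretch}
Let $H$ be an induced substructure of both $M$ and~$M'$. Suppose $M\setminus H$
is a row of an array of $M$ whose other rows form a $p$-tall array $F$ of~$H$.
Suppose the same holds for $M'$, with a $p$-tall array $F'$ of~$H$. If $F$ and
$F'$ have an entry in common, then the identity on $H$ extends to an isomorphism
$M\to M'$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:rows}, some set $Z$ is a row of both $F$ and~$F'$. For
$z\in Z$ let $c(z)\in M\setminus H$ and $c'(z)\in M'\setminus H$ be the new
entries in the column of~$z$. We extend the identity by $c(z)\mapsto c'(z)$.

Consider an atomic formula $\theta$ and tuples $\bar a\in H$ and $\bar z\in Z$
of total length at most~$r$. Choose a row $Z_1\ne Z$ of $F$ that avoids
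$\bar a$, and a row $Z_1'\ne Z$ of $F'$ that avoids $\bar a$ and~$Z_1$. Let
$\alpha$ and $\beta$ be the automorphisms of $H$ that exchange $Z$ with $Z_1$
and with $Z_1'$, respectively. Then $\alpha\beta\alpha$ exchanges $\alpha z$
with $\beta z$ for all $z\in Z$, and fixes everything else. Therefore
\[
M\models\theta(\bar a,c(\bar z))\iff H\models\theta(\bar a,\alpha\bar z)
\iff H\models\theta(\bar a,\beta\bar z)\iff M'\models\theta(\bar a,c'(\bar z)),
\]
where the outer equivalences come from exchanging the new rows with $Z_1$
and~$Z_1'$.
\end{proof}

\begin{theorem}\label{thm:count}
For every $r$ there is a constant $L$ such that every hereditary class of
relational structures of arity at most $r$ satisfies, for all~$n$,
\[
u_n\;\le\;2L^n\max_{1\le m\le n}\frac{\ell_m}{m!}.
\]
In particular, every hereditary small class is tiny.
\end{theorem}
\begin{proof}
Let $k\ge\max(1024,4r+8)$ be a power of two and $L=2^{34}k^4$. Consider a member
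$M$ of the class with $n$ elements and more than $L^n$ automorphisms. By
Lemma~\ref{lem:group} and Remark~\ref{rem:even}, for some even $s\ge k$ it has
$h\ge n/s^2$ pairwise disjoint arrays with $s$ rows and at most $p=2\sqrt s$
columns. We may assume that they are irreducible. Delete $s/2$ rows from each of
them. The resulting structure $H$ is in the class and has $n-\delta$ elements,
where $\delta\ge hs/2\ge512$. Let $X\subseteq H$ consist of one remaining entry
from each array.

We claim that $H$, $s$ and $X$ determine $M$ up to isomorphism. Suppose $M'$
leads to the same data. We put the deleted rows back one at a time,
simultaneously in $M$ and in $M'$, each time into the two arrays that contain
the same element $x\in X$. Since $s/2\ge3p+r+2$, Lemma~\ref{lem:shrink} shows
that the arrays are $p$-tall in every intermediate structure. If the two
intermediate structures are isomorphic by a map that fixes $H$ pointwise, we
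identify them along this map. The two arrays then still share the entry~$x$, so
by Lemma~\ref{lem:stretch} the isomorphism extends to the next row. This proves
the claim.

Now fix $H$ and $\delta$. There are at most $2\delta^2\le2^{\delta/2}$ possible
pairs $(s,h)$. For each of them the number of possible sets $X$ is at most
\[
\binom nh\le\Bigl(\frac{en}h\Bigr)^h\le(es^2)^h\le2^{hs/4}\le2^{\delta/2}.
\]
So $H$ arises from at most $2^\delta$ isomorphism types~$M$. Together with
Remark~\ref{rem:orbit} this yields
\[
u_n\;\le\;L^n\,\frac{\ell_n}{n!}+\sum_{\delta=1}^{n-1}2^\delta u_{n-\delta}.
\]
As $\sum_{\delta\ge1}(2/L)^\delta\le1/2$, the theorem follows by induction
on~$n$.
\end{proof}

The theorem is informative beyond small classes. For instance, if a hereditary
class has $\ell_n=n^{\alpha n+o(n)}$ with $\alpha\ge1$, then
$u_n=n^{(\alpha-1)n+o(n)}$.

\section{Counting types}

The \emph{type} of an element $b\in M$ over a set $W\subseteq M$ is the set of
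atomic formulas in one variable, with parameters from $W$, that $b$ satisfies.
For $B\subseteq M$ let $\pi_B(W)$ be the number of types over $W$ of elements
of~$B$. For $y\in W$ we abbreviate $W\setminus\{y\}$ to $W-y$ and put
\[
\partial_B(W,y)=\pi_B(W)-\pi_B(W-y).
\]
Each type over $W-y$ that is realised in $B$ contributes the number of its
realised extensions to $W$, minus one. So $\partial_B(W,y)$ cannot decrease when
$B$ grows.

For graphs, the inequality in the next lemma is an instance of the density bound
of Haussler, Littlestone and Warmuth~\cite{hlw}, which was applied to
neighbourhood complexity in~\cite{dmmpt}. To reach higher arities we use the
linear algebra proof of the Sauer--Shelah lemma~\cite{smolensky}. A similar
count of basis monomials has been used in multiclass learning~\cite{pabbaraju}.

\begin{lemma}\label{lem:density}
For every hereditary small class $\C$ there is a constant $D\ge1$ such that
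$\sum_{y\in W}\partial_B(W,y)\le D\,\pi_B(W)$ for all $M\in\C$ and all disjoint
$W,B\subseteq M$.
\end{lemma}
\begin{proof}
Suppose that the elements of $B$ realise all $2^j$ combinations of truth values
for some $j\ge 1$ atomic formulas over~$W$. These formulas have a set $Y$ of at
most $rj$ parameters. By adding to $Y$ any $j$ out of $2^j$ elements with
distinct types over $Y$, we get at least $(2^j/j)^j$ different labelled members
of $\C$ of size $\nu=|Y|+j\le(r+1)j$. So $(2^j/j)^j\le\nu!\,c^\nu$, which bounds
$j$ by a constant $d\ge1$ depending only on~$\C$.

Regard each atomic formula over $W$ as a $\{0,1\}$-valued function on the set of
types realised in~$B$. The products of distinct such functions span the space of
all real functions on this set. For any $d+1$ formulas some combination of truth
values is missing. The corresponding product of factors $\theta$ and $1-\theta$
vanishes, so the product of the $d+1$ formulas is a linear combination of
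shorter products. Hence the space has a basis of $\pi_B(W)$ products, each with
at most $d$ factors and so with at most $rd$ parameters.

The basis elements that do not mention $y$ are linearly independent and depend
only on the type over $W-y$. There are at most $\pi_B(W-y)$ of them, so at least
$\partial_B(W,y)$ basis elements mention~$y$. Summing over $y$ proves the lemma
with $D=rd$.
\end{proof}

If a set $W$ has many types, then we can keep or delete their realisations at
will, much as the paths of a subdivided clique are kept or deleted in~\cite{aa}.
This produces many substructures, but they might be isomorphic. To prevent this
we first select $O(|W|)$ realisations that make $W$ almost rigid. They play the
role of the spanning tree of bounded degree in the work of Bonnet et
al.~\cite{monotone,bdsz} on sparse small classes.

\begin{theorem}\label{thm:types}
For every hereditary small class $\C$ of relational structures there is a
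constant $C$ such that $\pi_M(W)\le C|W|$ for all $M\in\C$ and all non-empty
$W\subseteq M$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:count} there is $c\ge1$ with $u_n\le c^n$ for all~$n$. Let
$D$ be as in Lemma~\ref{lem:density}, and let $K$ be an integer that is
sufficiently large in terms of $c$, $D$ and~$r$. We call a pair $(W,B)$ of
disjoint non-empty subsets of $M\in\C$ \emph{rich} if $\partial_B(W,y)\ge K$ for
all $y\in W$. It is enough to show that there is no rich pair. For then, given
$W$, we can take $B=M\setminus W$ and remove the elements of $W$ one by one,
losing fewer than $K$ types at each step. This gives
$\pi_M(W)\le|W|+K|W|+\pi_B(\emptyset)$, and the last term is bounded in terms of
the signature.

So suppose $(W,B)$ is rich, with $|W|+|B|$ minimal, and let $m=|W|$. By
minimality the elements of $B$ have distinct types over~$W$. Two distinct
elements of $B$ are \emph{$y$-partners} if they have the same type over $W-y$.
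Let $E_y$ be the set of elements that have a $y$-partner, and note that
$|E_y|\le2\,\partial_B(W,y)$. For each $y$, choose a representative in $B$ for
every realised type over $W-y$, and let $B_y\subseteq E_y$ consist of $K$
non-representatives together with their representatives. Then $|B_y|\le2K$ and
$\partial_{B_y}(W,y)\ge K$. By minimality $B$ is the union of the sets~$B_y$.
With Lemma~\ref{lem:density} we get
\begin{equation}\label{eq:sizes}
Km/D\le|B|\le2Km\qquad\text{and}\qquad\sum_{y\in W}|E_y|\le4DKm.
\end{equation}

Our next aim is a colouring of $W$ that allows two elements of $B$ to point to a
few places where their types differ. Let $\chi_1,\ldots,\chi_r$ be functions
from $W$ to the positive integers. For distinct $b,b'\in B$ let $\Delta(b,b')$
be the non-empty family of parameter sets of those atomic formulas over $W$ on
which $b$ and $b'$ disagree. Put $T_0=\emptyset$. Given $T_{j-1}$, consider the
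sets $X\setminus T_{j-1}$ for $X\in\Delta(b,b')$, and let $U_j$ be the union of
those that have the least size. We obtain $T_j$ by adding to $T_{j-1}$ all
elements of $U_j$ at which $\chi_j$ attains its maximum on~$U_j$. The least size
drops at each step until it is zero. Hence $T(b,b')=T_r$ contains a member of
$\Delta(b,b')$.

Choose all values $\chi_j(w)$ independently, taking the value $i\ge1$ with
probability $2^{-i}$. Among $t\ge1$ such values the expected number of maximal
ones is $\sum_{i\ge1}t\,2^{-i}(1-2^{-i})^{t-1}$. This is at most~2, because the
$i$th term is twice the probability that there is a unique maximum and that it
equals $i+1$. As $U_j$ is independent of $\chi_j$, the expected size of
$T(b,b')$ is at most~$2r$. Each $B_y$ contains at most $2K^2$ unordered pairs.
By Markov's inequality we can therefore fix the functions so that
\begin{equation}\label{eq:colours}
\sum_{j=1}^r\sum_{w\in W}\chi_j(w)\le6rm\qquad\text{and}\qquad
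\sum_{y\in W}\ \sum_{\{b,b'\}\subseteq B_y}|T(b,b')|\le12rK^2m.
\end{equation}

For each unordered pair pick $X(b,b')\in\Delta(b,b')$ with
$X(b,b')\subseteq T(b,b')$. Draw an arrow from $y\in W$ to every element of
every set $X(b,b')$ with $\{b,b'\}\subseteq B_y$. At most $2rK^2$ arrows
leave~$y$. Suppose a non-empty set $Y\subseteq W$ is closed under following
arrows, and let $y\in Y$. The elements of $B_y$ have distinct types over $Y$, so
\[
\partial_B(Y,y)\ge\partial_{B_y}(Y,y)\ge|B_y|-\pi_{B_y}(W-y)\ge K.
\]
Thus $(Y,B)$ is rich, and $Y=W$ by minimality. It follows that we can enumerate
$W$ as $w_1,\ldots,w_m$ in such a way that for every $i\ge2$ there are
$y_i\in\{w_1,\ldots,w_{i-1}\}$ and distinct $b_i,b_i'\in B_{y_i}$ with
$w_i\in X(b_i,b_i')$. Let $B_0$ consist of all the elements $b_i$ and $b_i'$,
together with one $y_i$-partner for each. Then $|B_0|\le4m$.

By a \emph{placement} we mean an embedding $f$ of $M[W\cup B_0]$ into $M$ as an
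induced substructure that maps $W$ onto $W$, preserves $\chi_1,\ldots,\chi_r$,
and maps $B_0$ into~$B$. Since elements of $B$ are determined by their types, a
placement is determined by its restriction to~$W$. We claim that there are at
most $K^{9m}$ placements. A placement maps $y$-partners to $f(y)$-partners, and
it maps $T(b,b')$ onto $T(f(b),f(b'))$ for distinct $b,b'\in B_0$. So once
$f(y_i)$ is known, there are at most $|E_{f(y_i)}|^2\,|T(b_i,b_i')|$
possibilities for the triple $(f(b_i),f(b_i'),f(w_i))$. If we choose $f(w_1)$
and then these triples in turn, each uniformly among the choices that extend to
a placement, then we obtain a given placement $f$ with probability at least
$1/Q_f$, where
\[
Q_f=m\prod_{i=2}^m|E_{f(y_i)}|^2\,|T(b_i,b_i')|.
\]
Each $y$ occurs as $y_i$ at most $2rK^2$ times, and each pair $(y,\{b,b'\})$
occurs as $(y_i,\{b_i,b_i'\})$ at most $r$ times. By \eqref{eq:sizes} and
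\eqref{eq:colours},
\[
\sum_{i=2}^m|E_{f(y_i)}|\le8rDK^3m\qquad\text{and}\qquad
\sum_{i=2}^m|T(b_i,b_i')|\le12r^2K^2m.
\]
The inequality of arithmetic and geometric means now gives
$Q_f\le\bigl(2\cdot(16rDK^3)^2\cdot24r^2K^2\bigr)^m\le K^{9m}$. The claim
follows, since the probabilities add up to~1.

Finally, for every set $B'\subseteq B\setminus B_0$ of size $10m$ consider the
structure $M[W\cup B_0\cup B']$, decorated with its partition into these three
sets and with $\chi_1,\ldots,\chi_r$. By \eqref{eq:sizes} we have
$|B\setminus B_0|\ge Km/(2D)$, so there are at least $(K/(20D))^{10m}$ choices
for~$B'$. An isomorphism between the decorated structures for $B'$ and $B''$
restricts to a placement, and this placement together with $B'$
determines~$B''$. Hence the decorated structures have at least
\[
\bigl(K/(20D)\bigr)^{10m}\big/K^{9m}=\bigl(K/(20D)^{10}\bigr)^m
\]
isomorphism types. On the other hand, the underlying structures are members of
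$\C$ of a common size at most $15m$. Each has at most $3^{15m}$ partitions into
three sets, and there are at most $2^{6rm}$ sequences of $rm$ positive integers
with sum at most $6rm$. So there are at most $\bigl((3c)^{15}2^{6r}\bigr)^m$
isomorphism types. For sufficiently large $K$ this is a contradiction.
\end{proof}

\section{Transductions}

A \emph{(first-order) transduction} transforms a structure in four steps. It
forms the disjoint union of a fixed number of copies, with a binary relation
linking the copies of each element. It adds a fixed number of arbitrary unary
relations. It replaces the relations by finitely many new ones, defined by fixed
first-order formulas. Finally it passes to an arbitrary induced substructure. A
class is a \emph{transduction of $\C$} if there is one transduction that
produces all its members from members of~$\C$. Only the third step presents any
difficulty for counting, since a quantifier can refer to elements that are
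deleted afterwards.

\begin{lemma}\label{lem:quantifier}
Let $\C$ be a hereditary tiny class and $\theta(\bar x,z)$ a quantifier-free
formula. For $M\in\C$ let $M^+$ be the expansion of $M$ by the relation defined
by $\exists z\,\theta(\bar x,z)$. Then the class of induced substructures of the
structures $M^+$ is tiny.
\end{lemma}
\begin{proof}
Let $W\subseteq M$ have size~$n$. By Theorem~\ref{thm:types} there is a set
$W'\supseteq W$ of size at most $Cn$ that contains a realisation of every type
over $W$ realised in~$M$. For $\bar a\in W$, the formula
$\exists z\,\theta(\bar a,z)$ holds in $M$ if and only if it holds in $M[W']$.
So $M^+[W]$ is determined by $M[W']\in\C$ and its subset~$W$. Up to isomorphism
this leaves at most $\sum_{\nu\le Cn}2^\nu u_\nu=2^{O(n)}$ possibilities.
\end{proof}

We can now combine our results.

\begin{theorem}\label{thm:main}
For a hereditary class $\C$ of structures of a finite relational signature, the
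following are equivalent.
\begin{enumerate}
\item $\C$ is small.
\item $\C$ is tiny.
\item Every transduction of $\C$ is small.
\item Every transduction of $\C$ is tiny.
\end{enumerate}
\end{theorem}
\begin{proof}
$4\Rightarrow3$ by Remark~\ref{rem:orbit}, $3\Rightarrow1$ is trivial, and
$1\Rightarrow2$ by Theorem~\ref{thm:count}. For $2\Rightarrow4$ we check that
after each step of a transduction, the induced substructures of the structures
obtained so far form a tiny class.

An $n$-element substructure of $k$ linked copies of $M$ is determined by a
substructure of $M$ with at most $n$ elements, each marked by a subset of
$\{1,\ldots,k\}$. Each new unary relation contributes a factor of at most~$2^n$.
For the third step, write the defining formulas without universal quantifiers,
and add a relation for each of their subformulas, starting with the simplest.
(For a subformula without free variables the relation is nullary.) Each new
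relation is defined from earlier ones either without quantifiers, which does not
change the count, or as in Lemma~\ref{lem:quantifier}, which we apply to the
hereditary class reached at that point. Forgetting the auxiliary and the
original relations cannot increase the count.
\end{proof}

The proof also works for formulas with modular counting quantifiers. In
Lemma~\ref{lem:quantifier} one marks each element of $W'$ with the residue of
the number of realisations of its type.

The assumption that $\C$ is hereditary cannot be dropped. Consider the
$n$-vertex graphs that consist of an arbitrary graph on
$\lfloor\sqrt{n\log n}\rfloor$ vertices together with isolated vertices. They
satisfy $\ell_n\le2^nn^{n/2}$ and $u_n=n^{n/2-o(n)}$, so they form a class that
is small but not tiny. By taking the hereditary closure of these graphs for a
single large $n$, we also see that the maximum in Theorem~\ref{thm:count} cannot
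be replaced by $1+\ell_n/n!$.

A bound on the arities is necessary as well. Take $n!$ relation symbols of arity
$n$ for every~$n$. Consider the structures in which all relations are empty, and
the $n$-element structures in which one $n$-ary relation consists of all
injective tuples and all others are empty. This class is hereditary, and
$\ell_n=u_n=n!+1$.

\section{Sparsity and stability}

Theorem~\ref{thm:main} makes results on small classes of graphs available for
all graphs that can be defined in a hereditary small class of structures. We
give some examples, which lead back to the notions compared in~\cite{aa}.

A class of graphs is \emph{weakly sparse} if some complete bipartite graph is
not a subgraph of any member. It has \emph{bounded expansion} if for every $t$
there is a bound on the average degree of the graphs whose $t$-subdivision is a
subgraph of a member. It has \emph{linear neighbourhood complexity} if it
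satisfies the conclusion of Theorem~\ref{thm:types}. It is \emph{edge-stable} if
for some $t$ no member has vertices $a_1,\ldots,a_t,b_1,\ldots,b_t$ such that
$a_i$ and $b_j$ are adjacent exactly when $i\le j$. Finally, it is
\emph{monadically stable} if all classes of graphs that are transductions of it
are edge-stable, and \emph{monadically dependent} if the class of all graphs is
not a transduction of it.

\begin{fact}[Bonnet, Duron, Sylvester, Zamaraev \cite{bdsz}]\label{fact:sparse}
Every weakly sparse hereditary small class of graphs has bounded expansion.
\end{fact}

\begin{fact}[Ne\v set\v ril et al.\ \cite{noprs}]\label{fact:stable}
Every edge-stable, monadically dependent class of graphs is monadically stable.
\end{fact}

\begin{fact}[Dreier, Gajarsk\'y, Pilipczuk \cite{dgp}]\label{fact:dgp}
Let $\mathcal D$ be a monadically stable class of graphs such that every class
of graphs that is a transduction of $\mathcal D$ has linear neighbourhood
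complexity. Then $\mathcal D$ is a transduction of a class of bounded expansion.
\end{fact}

\begin{corollary}
Let $\mathcal D$ be a class of graphs that is a transduction of a hereditary
small class of relational structures. Then $\mathcal D$ has linear neighbourhood
complexity. If $\mathcal D$ is weakly sparse, then it has bounded expansion. If
$\mathcal D$ is edge-stable, then it is a transduction of a class of bounded
expansion.
\end{corollary}
\begin{proof}
We may replace $\mathcal D$ by its hereditary closure, which is small by
Theorem~\ref{thm:main}. The first two statements follow from
Theorem~\ref{thm:types} and Fact~\ref{fact:sparse}. By the same reasoning, every
class of graphs that is a transduction of $\mathcal D$ is small and has linear
neighbourhood complexity. In particular $\mathcal D$ is monadically dependent,
and the last statement follows from Facts~\ref{fact:stable} and~\ref{fact:dgp}.
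\end{proof}

\section{Conclusion}

For hereditary classes, smallness does not depend on whether structures are
counted with or without labels, and it is unaffected by colours and definable
relations. In this respect it behaves like the dividing lines of stability
theory, although it is defined purely by counting. The proofs use two notions
from that theory, indiscernible sets and types, but no stability assumption.

We have not tried to optimise the constant in Theorem~\ref{thm:count}, and it
would be interesting to know its best value for graphs. The theorem applies to
the finite substructures of a homogeneous structure of finite relational
signature, where it compares the numbers of orbits of the automorphism group on
$n$-element sets and on injective $n$-tuples. We do not know whether a similar
comparison holds for all oligomorphic groups, where there is no bound on the
arity.

\end{document}
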